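\documentclass[a4paper,10pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\ncRCD}{ncRCD}

\begin{document}
\title{Sharp volume bounds for the quantitative singular strata\\ of $\RCD$ spaces, with and without collapsing}
\author{Claude}
\date{Autonomous unpublished manuscript}
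\maketitle

\begin{abstract}
We prove that, in a unit ball of volume at least $v$ of a non collapsed $\RCD(K,N)$ space, the $k$-th quantitative singular stratum at scale $r$ has volume at most $Cv^{-A}r^{N-k}$, with $C$ and $A$ independent of $v$. We also prove that the singular strata are rectifiable. For $k=N-1$ the factor $v^{-A}$ can be dropped, while for every $1\le k\le N-2$ it cannot. The upper bounds come from packing estimates which hold on all $\RCD(K,N)$ spaces.
\end{abstract}

\tableofcontents

\section*{Introduction}

Cheeger and Colding \cite{CC} stratified the singular set of a non collapsed Ricci limit by the sets $\cS^k$ of points at which no tangent cone splits $\R^{k+1}$, and proved that $\dim_H\cS^k\le k$. De Philippis and Gigli \cite{DG18} did the same for $\ncRCD(K,N)$ spaces, that is, $\RCD(K,N)$ spaces whose reference measure is $\cH^N$. The quantitative stratum $\cS^k_{\eta,r}$ of Cheeger and Naber \cite{CN} consists of the points around which no ball of radius between $r$ and $1$ is $\eta$-close to a ball in a cone splitting $\R^{k+1}$. Antonelli, Bru\`e and Semola \cite{ABS} extended the main estimate of \cite{CN} to $\ncRCD$ spaces: if unit balls have volume at least $v$, then
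\[
\cH^N(\cS^k_{\eta,r}\cap B_{1/2}(p))\le c(K,N,v,\eta)\,r^{N-k-\eta}.
\]

The optimal exponent $N-k$ and the rectifiability of $\cS^k$ were obtained for non collapsed Ricci limits by Cheeger, Jiang and Naber \cite{CJN}. In the synthetic setting, Bru\`e, Naber and Semola \cite{BNS} treated codimension one: the boundary is rectifiable and its $r$-enlargement has volume at most $C(N,v)r$. In both papers the constants depend on $v$ in an unspecified way. For Alexandrov spaces, on the other hand, Li and Naber \cite{LN} proved sharp estimates with no lower volume bound at all.

Here we prove the bound with exponent $N-k$, and rectifiability, for all $k$ and all $\ncRCD$ spaces. We then ask whether, as for Alexandrov spaces, the assumption on the volume can be removed, and we answer this in the whole range $1\le k\le N-1$ of \cite{ABS}. For $k=N-1$ it can. For $1\le k\le N-2$ it cannot, and the best constant lies between $cv^{-1}$ and $Cv^{-A}$. To our knowledge these upper bounds are new also for smooth manifolds. As a consequence, the area of the boundary in a unit ball is bounded in terms of $K$ and $N$ only, and so is the $\cH^{N-1}$-measure of a unit ball in a collapsed limit. We do not determine the optimal $A$, and the dependence on $\eta$ is not effective.

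The analytic scheme of our proof is that of \cite{CJN}: one builds harmonic splitting maps whose error is \emph{linear} in the drop of a monotone quantity, and deduces that a fixed harmonic map does not degenerate at most singular points. We obtain the linear estimate from the Laplacian comparison, without the heat kernel entropy. In place of neck decompositions we use one stopping time argument, in a ball which is extremal for a weighted counting measure. Stopping at balls of low density is an idea from the proofs of discrete Reifenberg theorems \cite{NV,Mi,ENV}. The case $k=N-1$ combines a maximal function argument, as in \cite{BNS}, with an induction on the number of Euclidean factors, in the spirit of \cite{CC,LN}. The lower bound uses collapsing toric metrics with a long core. Metrics of this kind were recently used to disprove Yau's conjecture on the integral of the scalar curvature \cite{HZ,Xu,Ch}, and we claim no novelty for that mechanism.

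Section \ref{sec:prel} collects the background and proves the linear estimates. Section \ref{sec:main} contains the statements of the results and their proofs.

\section{Preliminaries}\label{sec:prel}

\subsection{$\RCD(K,N)$ spaces}

Throughout, $(X,\dist,\meas)$ is an $\RCD(K,N)$ space with $N\ge2$, full support and more than one point. There is no loss in taking $K\le0$. When we rescale around a point, we normalize $\meas$ so that the unit ball has measure one. Convergence of spaces is in the pointed measured Gromov--Hausdorff sense; we use compactness and stability of the $\RCD$ condition freely. We write $T_r(E)$ for the open $r$-enlargement of $E$, and set $\dist_x=\dist(x,\cdot)$ and $\psi_x=\dist_x^2/2$. Unless otherwise stated, $C$ depends only on $N$, and the radii in local estimates are at most a fixed multiple of $|K|^{-1/2}$. We need the following known facts.

\begin{enumerate}
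\item[(P1)] The ratio $\meas(B_s(x))/v_{K,N}(s)$ is nonincreasing, where $v_{K,N}$ is the model volume. Its limit as $s\to0$ is denoted by $\vartheta_N(x)\in(0,\infty]$, and $\vartheta_N\le1$ on $\ncRCD$ spaces \cite{DG18}. Spheres are negligible, and an $s$-separated subset of a ball of radius $t\ge s$ has at most $C(t/s)^N$ points. Balls support the $(2,2)$-Poincar\'e inequality \cite{Ra,HK}.

\item[(P2)] $\Delta\psi_x$ is a Radon measure, and $\Delta\psi_x\le(N+|K|\dist_x^2)\meas$ \cite{G15}.

\item[(P3)] If $X\ne B_{2s}(x)$, the solution $g\in W^{1,2}_0(B_s(x))$ of $\Delta g=f$ satisfies $\|g\|_\infty\le Cs^2\|f\|_\infty$, by Moser iteration \cite{BM}. If $\Delta g$ is a constant $b$ on $B_{2s}(x)$, then $\sup_{B_s(x)}|\nabla g|\le C(s^{-1}\fint_{B_{2s}(x)}|g|+s|b|)$ \cite{Ji}. There are cut-off functions $\varphi$ for $B_s(x)\subset B_{2s}(x)$ with $s|\nabla\varphi|+s^2|\Delta\varphi|\le C$ \cite{MN}.

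\item[(P4)] If $\Delta f$ is constant on an open set, then $|\nabla f|^2\in W^{1,2}_{\rm loc}$ and
\[
\cB(f):=\tfrac12\Delta|\nabla f|^2-\big(\tfrac1N(\Delta f)^2+K|\nabla f|^2\big)\meas
\]
is a nonnegative Radon measure there. If $f$ is harmonic, then $\cB(f)\ge|\nabla|\nabla f||^2\meas$ \cite{EKS,Sa,ZZ}. Since $\cB$ is quadratic, $\cB(f\pm g)\le2\cB(f)+2\cB(g)$.

\item[(P5)] Along a converging sequence of spaces, harmonic functions with bounded $W^{1,2}$ norm on a ball subconverge on smaller balls, uniformly and strongly in $W^{1,2}$, to a harmonic function. On smaller balls, every harmonic function on the limit arises in this way \cite{AH}. The same convergence holds for equibounded, equi-Lipschitz functions $f_n$ whose measure valued Laplacians tend to zero in total variation. Indeed, testing with strongly converging Lipschitz functions $\varphi_n$ shows that the limit is harmonic, and testing with $\varphi_nf_n$ gives convergence of the energies.

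\item[(P6)] If $K=0$ and $u_1,\dots,u_l$ are harmonic on $X$ with $\nabla u_a\cdot\nabla u_b=\delta_{ab}$, then $X=\R^l\times X'$ and $u$ is the projection. The factor $X'$ is a point or an $\RCD(0,N-l)$ space; see \cite{G13} and \cite[Section 1.4]{ABS}. An $\RCD(0,1)$ space other than a point is isometric to a line, a half-line, a segment or a circle \cite{KL}.
\end{enumerate}

For a harmonic function $h$ put $Q(h;x,s)=s^2\cB(h)(B_s(x))/\meas(B_s(x))$. Integration against a cut-off function, and the Poincar\'e inequality, give
\begin{gather}
Q(h;x,s)\le C\fint_{B_{2s}(x)}\Big(\big||\nabla h|^2-b\big|+|K|s^2|\nabla h|^2\Big)\di\meas\qquad\text{for all }b\in\R,\label{cacc}\\
\fint_{B_s(x)}\Big(|\nabla h|-\fint_{B_s(x)}|\nabla h|\Big)^2\di\meas\le CQ(h;x,s).\label{poin}
\end{gather}

We call a finite measure $\mu$ \emph{$k$-Frostman} if $\sup_{x,s}s^{-k}\mu(B_s(x))<\infty$. Such a measure is absolutely continuous with respect to $\cH^k$.

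\begin{lemma}\label{loc}
Let $K\ge-1$, let $\mu\neq0$ be $k$-Frostman and let $0<\eps\le1$. There are $s\le\eps$, $M>0$ and a compact set $S\subset\operatorname{supp}\mu$ of diameter less than $s$ such that $\mu(S)\ge Ms^k/C$ and $\mu(S\cap B_t(x))\le Mt^k$ for all $x$ and $t$.
\end{lemma}
\begin{proof}
Restrict $\mu$ to a closed ball of radius $\eps/2$ and positive measure, and let $M$ be the supremum of $t^{-k}\mu(B_t(x))$ for this restriction. Some ball of radius $s\le\eps$ gives at least $M/2$. Cover it by $C$ closed balls of radius $s/3$, and let $S$ be the part of the support of the restriction in the heaviest one.
\end{proof}

\subsection{Estimates which are linear in the volume energy}

For $0<s\le t$ we use the following variant of the volume energy of \cite{CN,ABS}:
\[
W(x;s,t)=\log\frac{\meas(B_s(x))}{v_{K,N}(s)}-\log\frac{\meas(B_t(x))}{v_{K,N}(t)}+|K|(t^2-s^2).
\]
It is nonnegative, scale invariant, continuous in $x$ and additive over adjacent intervals. It does not depend on the normalization of $\meas$.

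\begin{lemma}\label{defect}
For every bounded $w\in W^{1,2}_0(B_s(x))$,
\begin{equation}\label{pair}
\Big|\int(\nabla w\cdot\nabla\psi_x+Nw)\di\meas\Big|\le C\|w\|_\infty W(x;s,2s)\,\meas(B_s(x)).
\end{equation}
More precisely, $|\Delta\psi_x-N\meas|(B_s(x))\le CW(x;s,2s)\meas(B_s(x))$.
\end{lemma}
\begin{proof}
The first assertion follows from the second by approximation and truncation. Rescale to $s=1$ and put $W=W(x;1,2)\ge3|K|$. Let $\chi\ge0$ be smooth, equal to $1$ on $[0,1]$ and supported in $[0,2)$, and let $F(t)=N\chi(t)+t\chi'(t)$. By (P2), $\sigma=(N+|K|\dist_x^2)\meas-\Delta\psi_x$ is nonnegative. Hence
\[
\sigma(B_1(x))\le\int\chi(\dist_x)\di\sigma\le\int F(\dist_x)\di\meas+C|K|=-\int_1^2F'(t)\,\meas(B_t(x))\di t+C|K|.
\]
Now $\int_1^2F't^N\di t=-N\int_0^2(t^N\chi)'\di t=0$, and $|\meas(B_t(x))-t^N|\le CW$ on $[1,2]$.
\end{proof}

Let $a$ be piecewise $C^1$ and continuous on $[0,s]$, with $a(s)=0$, and put $\chi(t)=-\int_t^s\tau a(\tau)\di\tau$. Extend both functions by zero, so that $\nabla\chi(\dist_x)=a(\dist_x)\nabla\psi_x$. Let $w$ be a bounded Sobolev function with measure valued Laplacian near $\bar B_s(x)$. Applying \eqref{pair} to $a(\dist_x)w$ gives
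\begin{equation}\label{radial}
\Big|\int\chi(\dist_x)\di\Delta w-\int w\,\big(Na(\dist_x)+\dist_xa'(\dist_x)\big)\di\meas\Big|
\le C\|a\|_\infty\|w\|_\infty W(x;s,2s)\meas(B_s(x)).
\end{equation}
Take $s=1$, $0<\gamma<1$ and $Na(t)=1-\min\{\gamma^{-N},t^{-N}\}$. Then $\chi>0$ on $[0,1)$, and $Na+ta'=1-\gamma^{-N}\mathbf 1_{[0,\gamma)}$. If $h$ is harmonic and $|\nabla h|\le\Lambda$ near $\bar B_s(x)$, the choice $w=|\nabla h|^2-\fint_{B_\gamma(x)}|\nabla h|^2$ and scaling give
\begin{equation}\label{mean}
\Big|\fint_{B_s(x)}|\nabla h|^2-\fint_{B_{\gamma s}(x)}|\nabla h|^2\Big|\le C(N,\gamma)\big(Q(h;x,s)+\Lambda^2W(x;s,2s)\big).
\end{equation}

The next lemma replaces the sharp Poisson regularization of \cite{CJN}.

\begin{lemma}\label{poisson}
Suppose that $\meas(B_1(y))=1$ and $e:=W(y;1,100)\le1/4$. There is a function $U$ on $B_{10}(y)$ with $\Delta U=N$, $|\nabla U|\le C$ and
\[
\int_{B_{10}(y)}\big(|U-\psi_y|+|\nabla(U-\psi_y)|^2\big)\di\meas+\cB(U)(B_{10}(y))\le Ce.
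\]
\end{lemma}
\begin{proof}
Write $\psi=\psi_y$ and $B_s=B_s(y)$. The assumption gives $X\ne B_{80}$, since $N\log(5/4)>1/4$. Solve $\Delta U=N$ in $B_{40}$ with $h:=U-\psi\in W^{1,2}_0(B_{40})$. Since $\psi$ is constant on the boundary, (P3) gives $|h|\le C$ on $B_{40}$ and $|\nabla U|\le C$ on $B_{20}$. By \eqref{pair},
\[
\int|\nabla h|^2=-\int(\nabla h\cdot\nabla\psi+Nh)\le Ce.
\]
If $g\in W^{1,2}_0(B_{40})$ solves $\Delta g=\operatorname{sign}h$, then $|g|\le C$, and so
\[
\int|h|=-\int\nabla g\cdot\nabla h=\int(\nabla g\cdot\nabla\psi+Ng)\le Ce.
\]
Since $|\nabla\psi|^2=2\psi$, we have
\[
w:=|\nabla U|^2-2U=|\nabla h|^2+2\nabla h\cdot\nabla\psi-2h,\qquad \cB(U)=\tfrac12\Delta w+|K||\nabla U|^2\meas.
\]
Use \eqref{radial} with a smooth $\chi\ge0$ equal to $1$ on $[0,10]$ and supported in $[0,20)$. It gives $\cB(U)(B_{10})\le\frac12\int\zeta w+Ce$, where $\zeta$ is a $C$-Lipschitz function supported in $B_{20}$. The only term of $\int\zeta w$ still to be estimated is
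\[
\int\zeta\nabla h\cdot\nabla\psi=\int\big(\nabla(\zeta h)\cdot\nabla\psi+N\zeta h\big)-\int h\,(N\zeta+\nabla\zeta\cdot\nabla\psi).
\]
It is at most $Ce$ by \eqref{pair} and the $L^1$ bound for $h$.
\end{proof}

\subsection{Singular strata and cones}

Let $0\le k\le N-1$ be an integer, $\eta>0$ and $0\le r\le1$. As in \cite{CN,ABS}, $\cS^k_{\eta,r}$ is the set of $x\in X$ such that
\[
\dist_{GH}\big(B_s(x),B_s((0,z^*))\big)\ge\eta s\qquad\text{for all }s\in[r,1],\ s>0,
\]
and all cones $\R^{k+1}\times C(Z)$ with tip $(0,z^*)$. Here $C(Z)$ may be a point. We only test cones which are $\RCD(0,N)$ for some measure. Testing all cones would make the stratum smaller, and none of our results would change. The condition at each scale passes to limits of spaces, so the strata are closed. If $r\le s\le1$, then $\cS^k_{\eta,r}$ is contained in the stratum $\cS^k_{\eta,r/s}$ of $(X,\dist/s)$. On $\ncRCD$ spaces, $\cS^k=\bigcup_\eta\cS^k_{\eta,0}$ \cite[Section 2.1]{ABS}.

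A point $o$ of an $\RCD(0,N)$ space $Y$ is a \emph{vertex} if $\meas(B_t(o))/t^N$ is constant. If $W(x_n;R_n^{-1},R_n)\to0$ for some $R_n\to\infty$, then the curvature bounds tend to zero and every limit of $x_n$ is a vertex. By \cite{DG16}, a space with a vertex is the metric measure cone over a space $\Sigma$, which is either a point or $\RCD(N-2,N-1)$. (The two-point cross section is excluded by the splitting theorem, as $N\ge2$.)

Let $\phi_i$ be the eigenfunctions of $\Sigma$, with eigenvalues $\alpha_i(\alpha_i+N-2)$, where $0=\alpha_0<\alpha_1\le\dots$. The functions $\dist_o^{\alpha_i}\phi_i$ are harmonic, and every harmonic function $h$ on $B_R(o)$ expands in them \cite[Theorem 3.1]{Hu}. The expansion is orthogonal on each ball, so that
\begin{equation}\label{expand}
\fint_{B_t(o)}|\nabla h|^2=\sum_{i\ge1}b_i^2\,t^{2\alpha_i-2}\qquad(0<t<R),
\end{equation}
where the $b_i$ are the suitably normalized coefficients. By (P3), $\alpha_1\ge1$. Let $\ell$ be the number of exponents equal to $1$.

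\begin{lemma}\label{cone}
Let $o$ be a vertex of $Y$.
\begin{enumerate}
\item[(i)] $Y=\R^\ell\times C(Z)$ and $o=(0,z^*)$. The components of the projection $\pi:Y\to\R^\ell$ span the homogeneous harmonic functions of degree one. Every harmonic function of linear growth is an affine function of $\pi$.
\item[(ii)] Every vertex of $Y$ lies on the \emph{spine} $\R^\ell\times\{z^*\}$. If a nonzero $k$-Frostman measure is supported on vertices, then $\ell\ge k$ and its support contains $k+1$ affinely independent points.
\item[(iii)] If $o\in\cS^k_{\eta,1}$, then $\ell\le k$. If moreover $\ell=k$, all the exponents $\alpha_i>1$ are at least $1+\beta$, where $\beta=\beta(N,\eta)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h$ be harmonic and homogeneous of degree one. The averages \eqref{expand} are constant, so the instance of \eqref{radial} used for \eqref{mean} gives $\cB(h)=0$. Hence $|\nabla h|$ is constant. Polarization and (P6) give the splitting. The factor $\pi^{-1}(0)$ is invariant under dilations, so it is a cone. The last claim of (i) follows from (P3) and \eqref{expand}.

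If $y$ is another vertex, $\psi_o-\psi_y$ is harmonic by Lemma \ref{defect}, and it has linear growth. Thus $\psi_y=\psi_o-a\cdot\pi+b$ for some $a$ and $b$. The right hand side is minimal only at $(a,z^*)$, so $y=(a,z^*)$. A $k$-Frostman measure does not charge affine subspaces of dimension less than $k$, and (ii) follows.

The first claim of (iii) follows from (i). If the second failed, there would be a sequence of such cones with $\alpha_{k+1}\to1$. By (P5), a limit cone would carry $k+1$ harmonic functions with $\fint_{B_t(o)}\nabla h_a\cdot\nabla h_b=\delta_{ab}$ for all $t$. By \eqref{expand} it would have $\ell\ge k+1$, although its vertex is in $\cS^k_{\eta,1}$.
\end{proof}

\section{Volume bounds for the quantitative strata}\label{sec:main}

\subsection{Statements and basic consequences}

A set is \emph{$k$-rectifiable} if, up to an $\cH^k$-negligible set, it is a countable union of bi-Lipschitz images of subsets of $\R^k$.

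\begin{theorem}\label{main}
Given $K\in\R$, $N\ge2$ and $\eta>0$, there are $A=A(N,\eta)$ and $C=C(K,N,\eta)$ with the following property. Let $(X,\dist,\cH^N)$ be an $\ncRCD(K,N)$ space with $\cH^N(B_1(p))\ge v>0$. Then, for all $0<r\le1$,
\begin{align}
\cH^N\big(T_r(\cS^k_{\eta,r})\cap B_1(p)\big)&\le Cv^{-A}r^{N-k}\qquad(0\le k\le N-2),\label{vol1}\\
\cH^N\big(T_r(\cS^{N-1}_{\eta,r})\cap B_1(p)\big)&\le Cr.\label{vol2}
\end{align}
Moreover, for $0\le k\le N-1$ the set $\cS^k$ is $k$-rectifiable, and at $\cH^k$-almost every point of $\cS^k$ every tangent cone splits $\R^k$.
\end{theorem}

The space $\R^k\times[0,\infty)^{N-k}$ shows that the exponent $N-k$ is optimal. A negative power of $v$ is also necessary in \eqref{vol1}.

\begin{proposition}\label{example}
Let $1\le k\le N-2$ be integers. There are $\eta,c>0$, depending only on $N$, such that for every small $v>0$ there are pointed $\ncRCD(0,N)$ spaces and arbitrarily small $r$ with
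\[
\cH^N(B_1(p))\ge v,\qquad\cH^N\big(\cS^k_{\eta,r}\cap B_{1/2}(p)\big)\ge c\,v^{-1}r^{N-k}.
\]
For $k=N-2$ these spaces are smooth complete Riemannian manifolds.
\end{proposition}

Theorem \ref{main} follows from two results in which collapsing is allowed.

\begin{theorem}\label{pack}
Let $(X,\dist,\meas)$ be $\RCD(K,N)$, and let $x_1,\dots,x_m\in\cS^k_{\eta,r}\cap B_2(p)$ be $r$-separated, where $0<r\le1$. Then, with $A=A(N,\eta)$,
\begin{equation}\label{weighted}
\sum_{i=1}^m\Big(\frac{r^N\meas(B_1(x_i))}{\meas(B_r(x_i))}\Big)^A\le C(K,N,\eta)\,r^{-k}.
\end{equation}
Moreover $\cS^k_{\eta,0}\cap\{\vartheta_N<\infty\}$ is $k$-rectifiable, and at $\cH^k$-almost every point of it every tangent cone splits $\R^k$.
\end{theorem}

\begin{theorem}\label{top}
Let $N\ge2$ be an integer, let $(X,\dist,\meas)$ be $\RCD(K,N)$ and let $0<r\le1$. Every $r$-separated subset of $\cS^{N-1}_{\eta,r}\cap B_2(p)$ has at most $C(K,N,\eta)r^{1-N}$ points.
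\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
For an $\ncRCD$ space $N$ is an integer \cite{DG18}. Take a maximal $r$-separated subset $\{x_i\}$ of $\cS^k_{\eta,r}\cap B_2(p)$. The balls $B_{2r}(x_i)$ cover the set to be estimated. By (P1), $\cH^N(B_{2r}(x_i))\le Cr^N$ and $\cH^N(B_1(x_i))\ge v/C$, with $C=C(K,N)$. Now apply Theorems \ref{pack} and \ref{top}.
\end{proof}

\subsubsection{The boundary and collapsed limits}

Let $\partial X$ be the closure of $\cS^{N-1}\setminus\cS^{N-2}$. Part (i) below removes the dependence on $v$ from the measure bounds of \cite[Theorem 1.4]{BNS}. Part (ii) applies to collapsed limits of $N$-manifolds and of $\ncRCD(K,N)$ spaces, and it refines the bound $\dim_H\le N-1$ of \cite{CC,DG18}.

\begin{corollary}
Let $N\ge2$ be an integer. There is $C=C(K,N)$ such that:
\begin{enumerate}
\item[(i)] on every $\ncRCD(K,N)$ space, $\cH^{N-1}(\partial X\cap B_1(p))\le C$ and $\cH^N(T_r(\partial X)\cap B_1(p))\le Cr$ for $0<r\le1$;
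\item[(ii)] on every $\RCD(K,N)$ space of essential dimension less than $N$, $\cH^{N-1}(B_1(p))\le C$.
\end{enumerate}
\end{corollary}
\begin{proof}
It is shown in \cite[Section 2.1.1]{ABS} that $\partial X\subset\cS^{N-1}_{\eta(N),0}$, after a rescaling which depends only on $K$ and $N$. In case (ii) we have $X=\cS^{N-1}_{\eta,0}$ for some $\eta=\eta(K,N)$. Otherwise a limit of rescalings of such spaces would contain a Euclidean $N$-ball, against the lower semicontinuity of the essential dimension \cite{Ki}. In both cases Theorem \ref{top} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{pack}}

We cover $B_2(p)$ by smaller balls and rescale, so that $-1\le K\le0$. This changes the constant $C$ but not the exponent $A$.

\subsubsection{The key lemma and the conclusion}

The following lemma is proved in Section \ref{sec:key}.

\begin{lemma}\label{key}
Given $N$, $\eta$ and $c_0>0$, there are $\delta,c\in(0,1)$ such that the following holds with $A=(2N+1)\delta^{-2}$. Let $0\le r\le\delta^3$, and let $\mu$ be a measure concentrated on a compact set $S\subset\cS^k_{\eta,r}$ of diameter less than $1$. Suppose that $\mu(S)\ge c_0$ and
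\begin{equation}\label{H}
\int_{B_s(x)}e^{AW(y;s/\delta,1/\delta)}\di\mu(y)\le s^k\qquad\text{for all }x\in X\text{ and }s\in[r,1],\ s>0.
\end{equation}
Then there are a Borel set $G\subset S$ with $\mu(G)\ge c_0/2$ and a Lipschitz map $u:S\to\R^k$ such that, for all $x,x'\in G$,
\begin{enumerate}
\item[(a)] $\mu(B_s(x))\ge cs^k$ whenever $r/\delta^3\le s\le1$ and $s>0$;
\item[(b)] $|u(x)-u(x')|\ge\dist(x,x')/2$ whenever $\dist(x,x')\ge r/\delta^3$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{pack}]
We use Lemma \ref{key} with a small $c_0=c_0(N)$. Define
\[
M=\sup_{x\in X,\ r\le s\le1}\ \Big(\frac rs\Big)^k\sum_{x_i\in B_s(x)}e^{-AW(x_i;r/\delta,s/\delta)}.
\]
We claim that $M\le C(N,\eta)$. Choose a ball $B_s(x)$ giving at least $M/2$. If $r/s>\delta^3$, the claim follows from (P1). Otherwise rescale this ball to unit radius, and give its point $x_i$ the mass $M^{-1}(r/s)^ke^{-AW(x_i;r/\delta,s/\delta)}$. The points in some ball of radius $1/3$ have total mass at least $c_0$; let $\mu$ be the resulting measure on them. By the additivity of $W$ and the definition of $M$, \eqref{H} holds with $r'=r/s$ in place of $r$. A ball of radius $r'/\delta^3$ contains at most $C\delta^{-3N}$ atoms, so (a) gives
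\[
c\,(r'/\delta^3)^k\le C\delta^{-3N}(r')^k/M.
\]
This proves the claim. Now take $s=1$ in the definition of $M$ and observe that
\[
W(x_i;r/\delta,1/\delta)\le W(x_i;r,1/\delta)\le\log\frac{\meas(B_r(x_i))}{r^N\meas(B_1(x_i))}+C(N,\delta).
\]
Covering $B_2(p)$ by unit balls, we obtain \eqref{weighted}.

By \eqref{weighted}, the set $\cS^k_{\eta,0}\cap\{\vartheta_N<\infty\}$ is $\sigma$-finite for $\cH^k$. This settles the case $k=0$. For $k\ge1$, let $E$ be a Borel subset with $0<\cH^k(E)<\infty$. By exhaustion it is enough to find a subset of $E$ of positive measure with the required properties.

The upper $k$-density of $\cH^k|_E$ is finite almost everywhere \cite[2.10.19]{Fe}. By Egorov's theorem we may therefore shrink $E$ to a compact set of positive measure such that $\mu=\cH^k|_E$ is $k$-Frostman and $W(y;0^+,t)\to0$ as $t\to0$, uniformly for $y\in E$. Apply Lemma \ref{loc} with $\eps$ so small that $AW(y;0^+,\eps/\delta)\le1$ on $E$. After rescaling and normalizing, Lemma \ref{key} applies with $r=0$.

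By (b), $u$ is bi-Lipschitz on $G$. By (a), every blow-up of $\mu$ at a point of $G$ is nonzero. It is $k$-Frostman on bounded sets, and it is supported on vertices because the convergence of $W$ is uniform. By Lemma \ref{cone}(ii), the tangent cone splits $\R^k$.
\end{proof}

\subsubsection{Proof of the key lemma}\label{sec:key}

Two constants, $\gamma=\gamma(N,\eta)\le1/100$ and $c_1=c_1(N,c_0)\le c_0$, will be specified in Steps 3 and 6. Consider any sequence of data satisfying the assumptions with $\delta=\delta_n\to0$. It suffices to prove the conclusion, with $c=\gamma^kc_1$, for infinitely many $n$. We omit the index $n$. Note that \eqref{H} implies $\mu(B_s(x))\le s^k$, and in particular $\mu(S)\le1$.

\medskip\noindent\textbf{Step 1. Active pairs.}
Let $s\le1$, $0<\lambda\le\delta$ and $\delta\lambda s\ge r$. Cover $B_{2s}(x)$ by $C\lambda^{-2N}$ balls of radius $\delta\lambda s$. Then \eqref{H} and Chebyshev's inequality give
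\begin{equation}\label{tail}
\mu\big\{y\in B_{2s}(x):W(y;\lambda s,1/\delta)>\delta^2\log(1/\lambda)\big\}\le C\lambda^{A\delta^2-2N}s^k=C\lambda s^k.
\end{equation}
Put $s_j=\gamma^j$. From now on $j$ ranges over the integers $j\ge0$ with $s_j\ge r/\delta^2$. Define
\begin{gather*}
P_j=\{y\in S:W(y;\delta s_j,1/\delta)\le\delta\},\qquad e_j(y)=W(y;s_j,100s_j)\mathbf 1_{P_j}(y),\\
E_j(x)=s_j^{-k}\int_{B_{s_j}(x)}e_j\di\mu.
\end{gather*}
The sets $P_j$ decrease, and \eqref{tail} with $\lambda=\delta$ gives
\begin{equation}\label{pinched}
\mu(B_{s_j}(x)\setminus P_j)\le C\delta s_j^k.
\end{equation}
Additivity of $W$ gives $\sum_je_j\le\delta$. Hence $\int\sum_jE_j\di\mu\le\sum_j\int e_j\di\mu\le\delta$, by Fubini's theorem. The set $D=\{x\in S:\sum_jE_j(x)>\sqrt\delta\}$ therefore has $\mu(D)\le\sqrt\delta$.

We call $(x,j)$ \emph{active} if $x\in S\setminus D$ and $\mu(B_{s_i}(x))\ge c_1s_i^k$ for all $i\le j$. The pair $(x,0)$ is active for every $x\in S\setminus D$.

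\medskip\noindent\textbf{Step 2. Blow-ups and the map $u$.}
Along any subsequence, choose active pairs $(x,j)$ and points $z\in P_j\cap B_{s_j}(x)$; these exist by \eqref{pinched}. Rescale by $s_j$ around $z$ and pass to a limit $(Y,o)$. We call this a \emph{blow-up}, and we write $E=E_j(x)\le\sqrt\delta$. The point $o$ is a vertex and belongs to $\cS^k_{\eta,1}$, so $\ell\le k$.

By \eqref{pinched} and Chebyshev's inequality, the set
\[
F=\{y\in P_j\cap B_{s_j}(x):e_j(y)\le4E/c_1\}
\]
has measure at least $c_1s_j^k/2$. A weak limit of $s_j^{-k}\mu|_F$ is thus a nonzero $k$-Frostman measure supported on vertices. By Lemma \ref{cone}(ii), $\ell=k$, and there are $y_0,\dots,y_k\in F$ converging to affinely independent points $(a_i,z^*)$ of the spine. In the rescaled space, Lemma \ref{poisson} gives functions $U_i$ on $B_8(z)$ with $\Delta U_i=N$ and
\begin{equation}\label{frame}
\int_{B_8(z)}\big(|U_i-\psi_{y_i}|+|\nabla(U_i-\psi_{y_i})|^2\big)\di\meas+\cB(U_i)(B_8(z))\le CE/c_1.
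\end{equation}
The harmonic functions $U_0-U_i$ converge to $(a_i-a_0)\cdot\pi$, up to constants. Taking fixed linear combinations, we obtain harmonic maps $V:B_8(z)\to\R^k$ with
\begin{equation}\label{V}
V\to\pi,\qquad\cB(\xi\cdot V)(B_8(z))=O(E)\quad\text{for }|\xi|=1.
\end{equation}
The constant in $O(E)$ may depend on the blow-up, but not on $n$.

We do this once with $j=0$, keep the corresponding subsequence, and let $u$ be the resulting map $V$. By (P3), $|\nabla u|\le C$ on $T_5(S)$. Uniformly for $z\in S$ and $|\xi|=1$, we have
\begin{equation}\label{start}
Q(\xi\cdot u;z,1)\to0,\qquad\fint_{B_1(z)}|\nabla(\xi\cdot u)|^2\to1.
\end{equation}

\medskip\noindent\textbf{Step 3. Decay of $Q$.}
We claim that there is $C_1$ such that, for all large $n$,
\begin{equation}\label{decay}
Q(h;z,s_{j+1})\le\tfrac12Q(h;z,s_j)+C_1E_j(x)
\end{equation}
whenever $(x,j)$ is active, $z\in P_j\cap B_{s_j}(x)$ and $h=\xi\cdot u$ with $|\xi|=1$.

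If not, there is a blow-up along which \eqref{decay} fails with constants tending to infinity. Rescale $h$ together with the distance, and write $B_t=B_t(z)$ and $Q_t=Q(\cdot\,;z,t)$. Decompose $h=a\cdot V+g$, where $\int_{B_{1/2}}\nabla g\cdot\nabla V=0$. By \eqref{V}, $|a|\le C$.

Put $m^2=\fint_{B_1}|\nabla g|^2$. If $m>0$, then $g/m$ subconverges, up to constants, to a harmonic function on $B_1(o)$ whose expansion has no terms of degree one. By \eqref{expand} and Lemma \ref{cone}(iii), for each fixed $t\le1/2$ and for $n$ large,
\begin{equation}\label{gap}
\fint_{B_t}|\nabla g|^2\le2t^{2\beta}m^2.
\end{equation}
This is also true if $m=0$. Fix $t_0\le1/2$ with $4t_0^{2\beta}\le1/2$, and let $\bar m=\fint_{B_1}|\nabla g|$. By \eqref{poin} and \eqref{gap},
\[
m^2\le\bar m^2+CQ_1(g)\le2\fint_{B_{t_0}}|\nabla g|^2+Ct_0^{-N}Q_1(g)\le\tfrac12m^2+Ct_0^{-N}Q_1(g).
\]
So $m^2\le C(N,\eta)Q_1(g)$. Now \eqref{cacc} with $b=0$, and \eqref{gap} with $t=2\gamma$, give
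\[
Q_\gamma(g)\le C(N,\eta)\gamma^{2\beta}Q_1(g)\le\tfrac18Q_1(g).
\]
The last inequality is our choice of $\gamma$. Finally, by (P4) and \eqref{V},
\[
Q_\gamma(h)\le2Q_\gamma(g)+O(E)\le\tfrac14Q_1(g)+O(E)\le\tfrac12Q_1(h)+O(E),
\]
a contradiction.

\medskip\noindent\textbf{Step 4. The map $u$ does not degenerate.}
Let $(x,j)$, $z$ and $h$ be as in \eqref{decay}. For every $i\le j$ the pair $(x,i)$ is active and $z\in P_i\cap B_{s_i}(x)$. Summing \eqref{decay}, we get
\[
\sum_{i\le j}Q(h;z,s_i)\le2Q(h;z,1)+2C_1\sqrt\delta.
\]
Also $\sum_{i\le j}W(z;s_i,2s_i)\le\delta$. By \eqref{mean} and \eqref{start}, it follows that $Q(h;z,s_j)\to0$ and $\fint_{B_{s_j}(z)}|\nabla h|^2\to1$, uniformly in all the choices.

In any blow-up, the maps $(u-u(z))/s_j$ therefore subconverge on $B_4(o)$ to a harmonic map $u_\infty$. By \eqref{poin}, $|\nabla(\xi\cdot u_\infty)|=|\xi|$ on $B_1(o)$. By \eqref{expand}, only terms of degree one can occur in $u_\infty$. Hence
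\begin{equation}\label{iso}
u_\infty=O\pi\quad\text{on }B_4(o),\text{ for an orthogonal matrix }O.
\end{equation}

\medskip\noindent\textbf{Step 5. Most points stay close to the spine.}
Let $\mathcal N_j$ be a maximal $s_j$-separated subset of $\{x:(x,j)\text{ is active}\}$. For $x\in\mathcal N_j$ put
\[
\lambda=\lambda_j(x)=\max\{E_j(x)^2,\ \delta s_j,\ r/(\delta s_j)\}\le\delta.
\]
Let $L_j(x)$ be the set in \eqref{tail} with this $\lambda$ and $s=s_j$, and let $L$ be the union of all the sets $L_j(x)$. The balls $B_{s_j}(x)$, $x\in\mathcal N_j$, have bounded overlap. Thus
\[
\sum_{x\in\mathcal N_j}s_j^kE_j(x)\le C\int e_j\di\mu,\qquad\sum_{x\in\mathcal N_j}s_j^k\le C/c_1.
\]
Since $\sum_j(\delta s_j+r/(\delta s_j))\le4\delta$, we deduce from \eqref{tail} that $\mu(L)\le C\delta/c_1$.

We claim that, in a blow-up with $x\in\mathcal N_j$, points $x'\in(S\setminus L)\cap B_{2s_j}(x)$ can only accumulate on the spine. Suppose that they converge to $(a,z')$, with $\rho=\dist(z',z^*)>0$.

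In the rescaled space, $W(x';\lambda,1)\le\delta^2\log(1/\lambda)$. The interval $[\lambda^{1/(4N)},\lambda^{1/(8N)}]$ contains $\lfloor\log\lambda/\log\delta\rfloor$ non-overlapping intervals whose endpoints have ratio $\delta^{-1/(8N)}$. On one of them the energy of $x'$ is at most $2\delta^2\log(1/\delta)$. Let $t$ be the geometric mean of its endpoints. Then $t\to0$ and $Et^{-N}\le\lambda^{1/4}\to0$. Rescaling further by $t$ around $x'$, we obtain in the limit a space $\hat Y$ with a vertex. Since $ts_j\ge r$, this vertex is in $\cS^k_{\eta,1}$, and so $\ell(\hat Y)\le k$.

Consider the functions $f_i=(\psi_{y_i}-\psi_{y_i}(x'))/t$, $0\le i\le k$, in the space rescaled by $t$. By Lemma \ref{defect} and (P1), the total variation of their Laplacians on any fixed ball is $O(t+Et^{1-N})\to0$. By (P5) they subconverge strongly to harmonic functions $\hat f_i$ on $\hat Y$, and
\[
|\nabla\hat f_i|^2=\lim\dist(x',y_i)^2=|a-a_i|^2+\rho^2.
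\]
Apply \eqref{poin} to $U_i-U_l$ and use \eqref{frame}. We find constants $m_{il}\to|a_i-a_l|$ such that, before the second rescaling,
\[
\int_{B_4(z)}\big(|\nabla(\psi_{y_i}-\psi_{y_l})|-m_{il}\big)^2\di\meas\le CE/c_1.
\]
As $Et^{-N}\to0$, this gives $|\nabla(\hat f_i-\hat f_l)|=|a_i-a_l|$. Hence the gradients $\nabla\hat f_i$ have the same Gram matrix as the vectors $(a-a_i,\rho)\in\R^{k+1}$. These vectors are linearly independent. By Lemma \ref{cone}(i), $\ell(\hat Y)\ge k+1$. This contradiction proves the claim.

\medskip\noindent\textbf{Step 6. Conclusion.}
For all large $n$ we have
\begin{equation}\label{bilip}
|u(x)-u(x')|\ge\tfrac12\dist(x,x')
\end{equation}
whenever $x,x'\in S\setminus L$, the pair $(x,j)$ is active and $s_{j+1}/5\le\dist(x,x')\le s_j$. Indeed, both points lie in $B_{2s_j}(\bar x)$ for some $\bar x\in\mathcal N_j$. In a blow-up at $(\bar x,j)$ they converge to distinct points of the spine, by Step 5. On the spine $u_\infty$ is an isometry, by \eqref{iso}.

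Let $G$ be the set of $x\in S\setminus(D\cup L)$ such that $(x,j)$ is active for all $j$. For $\delta\le\gamma$, (a) follows from the definition of $G$ and (b) from \eqref{bilip}. It remains to estimate the measure of $G'=S\setminus(D\cup L\cup G)$.

For $x\in G'$, let $j(x)\ge1$ be the first inactive index and put $\rho(x)=s_{j(x)}$. Thus $\mu(B_{\rho(x)}(x))<c_1\rho(x)^k$. By Vitali's lemma, $G'$ is covered by balls $B_{\rho_a}(x_a)$, with $x_a\in G'$ and $\rho_a=\rho(x_a)$, such that $\dist(x_a,x_b)\ge\max\{\rho_a,\rho_b\}/5$ for $a\ne b$. Apply \eqref{bilip} with the largest $j<j(x_a)$ such that $\dist(x_a,x_b)\le s_j$. It follows that the Euclidean balls $B_{\rho_a/20}(u(x_a))$ are disjoint. They lie in a ball of radius $C$, so $\sum_a\rho_a^k\le C$ and $\mu(G')\le Cc_1$.

We choose $c_1$ so that $Cc_1\le c_0/4$. Then $\mu(G)\ge\frac34c_0-\sqrt\delta-C\delta/c_1\ge c_0/2$ for $n$ large.\qed

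\subsection{Proof of Theorem \ref{top}}

In this section $N$ is an integer. An \emph{admissible sequence} consists of pointed $\RCD(K_n,N)$ spaces $(X_n,p_n)$ with $K_n\to0$, numbers $0\le r_n\to0$, and measures $\mu_n$ concentrated on $S_n=\cS^{N-1}_{\eta,r_n}\cap\bar B_1(p_n)$. We require that
\[
\mu_n(B_s(x))\le s^{N-1}\qquad\text{for all }x\text{ and }r_n<s\le1,
\]
and that $(X_n,p_n,\mu_n)$ converges to a limit $(Y,p,\mu)$ with $\mu\neq0$. Then $\mu$ is $(N-1)$-Frostman and is supported in $\cS^{N-1}_{\eta,0}$.

\begin{proposition}\label{dense}
For every admissible sequence there are $c,\Lambda>0$ and, for infinitely many $n$, points $x_n$ and radii $t_n>\Lambda r_n$ such that
\[
\mu_n(B_s(x_n))\ge cs^{N-1}\qquad\text{for all }\Lambda r_n<s\le t_n.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{top}]
By covering and scaling, it is enough to prove the theorem for one negative value of $K$, which may depend on $N$ and $\eta$. If there is no such value, we find $\RCD(-1/n,N)$ spaces and finite $r_n$-separated sets $F_n\subset\cS^{N-1}_{\eta,r_n}$ with
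\[
M_n=\sup_{x,\ r_n\le s\le1}(r_n/s)^{N-1}\#(F_n\cap B_s(x))\to\infty.
\]
Take balls giving at least $M_n/2$. By (P1), their radii $s_n$ satisfy $r_n'=r_n/s_n\to0$. Rescale them to unit radius and give the mass $(r_n')^{N-1}/M_n$ to each point of $F_n$ which they contain. A subsequence is admissible. A ball of radius at most $2\Lambda r_n'$ has measure at most $C(N,\Lambda)(r_n')^{N-1}/M_n$. This contradicts Proposition \ref{dense}.
\end{proof}

We prove Proposition \ref{dense} by downward induction on the dimension of a Euclidean factor of $Y$.

\subsubsection{Limits which split $\R^{N-1}$}

Suppose that $Y$ splits $\R^{N-1}$. By (P5), there are harmonic maps $u=u_n:B_{100}(p_n)\to\R^{N-1}$ converging to the projection. Let $\sigma_n$ be the sum of the measures $\cB(u^a)$ over the components of $u$. By \eqref{cacc}, $\sigma_n(B_{20}(p_n))\to0$. Choose $\eps_n\to0$ with $\sigma_n(B_{20}(p_n))/\eps_n\to0$, and put
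\[
G_n=\{x\in S_n:\sigma_n(B_s(x))\le\eps_ns^{N-1}\text{ for all }r_n<s\le10\}.
\]
Vitali's lemma and the growth bound for $\mu_n$ give $\mu_n(S_n\setminus G_n)\to0$.

Let $x\in G_n$ and $h=\xi\cdot u$ with $|\xi|=1$. Since $\meas(B_s(x))\ge s^N/C$, we have $Q(h;x,s)\le C\eps_ns$ for $r_n<s\le10$. By \eqref{poin}, the averages of $|\nabla h|$ at consecutive dyadic scales differ by at most $C\sqrt{\eps_ns}$. These errors are summable, so the averages tend to $1$ uniformly. By (P5) and (P6), we obtain the following.
\begin{itemize}
\item[($*$)] If we rescale around points of $G_n$ by radii $s_n\in(r_n,2]$, a subsequence converges to a product $\R^{N-1}\times Y'$, and the rescaled maps $u$ converge to the projection. The factor $Y'$ is a point, a line, a half-line, a segment or a circle.
\end{itemize}
When $s_n$ does not tend to zero, ($*$) is just the original convergence, on the domain of $u$.

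Call a pair of distinct points $x,y$ \emph{vertical} if $|u(x)-u(y)|\le\dist(x,y)/2$. Call $x$ \emph{thick at scale $s$} if it forms a vertical pair with some $y$ such that $s\le\dist(x,y)\le2s$. There is $\Lambda\ge1$ such that the following two statements hold for all large $n$.
\begin{enumerate}
\item[(i)] If $x\in G_n$ is thick at a scale $s\in(r_n,2]$, then it is thick at scale $s/2$.
\item[(ii)] If $x,y\in G_n$ form a vertical pair and $d=\dist(x,y)\in(\Lambda r_n,1/2]$, then $x$ is not thick at any scale in $[2d,4d]$.
\end{enumerate}

Both are proved by contradiction, using ($*$). For (i), rescale by $s$. In the limit, $Y'$ contains a point at distance at least $\sqrt3/2$ from the projection of $x$, and hence one at distance $3/4$. Points converging to the corresponding point of the fiber through $x$ show that $x$ is thick at scale $s/2$.

For (ii), rescale by $d$, along a sequence with $r_n/d\to0$. The limits of $x$ and $y$ have distinct projections on $Y'$, and neither has a Euclidean neighbourhood. So $Y'$ is a segment of length at most $1$, with these projections as endpoints. Any two points at distance $R\ge2$ in the limit then have projections on $\R^{N-1}$ at distance at least $\sqrt3R/2>R/2$. This excludes thickness and proves (ii).

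Now consider a subset of $G_n$ in which all pairs are vertical and all distances exceed $\Lambda r_n$. If three of its points satisfied $\dist(x,y')\ge4\dist(x,y)$, then $x$ would be thick at scale $\dist(x,y')$, and iterating (i) would contradict (ii). Hence all the distances in this subset agree up to a factor $16$. By (P1), it has at most $C$ points.

Suppose that every $x\in G_n$ has a radius $\rho\in(5\Lambda r_n,1]$ with $\mu_n(B_\rho(x))<c\rho^{N-1}$. By Vitali's lemma, $G_n$ is covered by such balls $B_{\rho_a}(x_a)$ with $\dist(x_a,x_b)\ge\max\{\rho_a,\rho_b\}/5$. If two of the Euclidean balls $B_{\rho_a/20}(u(x_a))$ meet, the corresponding pair is vertical. So these balls have overlap at most $C$. It follows that $\sum_a\rho_a^{N-1}\le C$ and $\mu_n(G_n)\le Cc$. For $c$ small and $n$ large this is impossible, since $\mu_n(G_n)\to\mu(Y)>0$. This proves Proposition \ref{dense} in the present case, with $t_n=1$ and $5\Lambda$ in place of $\Lambda$.

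\subsubsection{Gaining a Euclidean factor}

\begin{lemma}\label{gain}
Let $Y$ be an $\RCD(0,N)$ space which splits $\R^j$, with $j<N-1$, and let $\mu\ne0$ be $(N-1)$-Frostman. There is a compact set $E$ with $\mu(E)>0$ and the following property. Suppose that $s_n\to0$, $y_n\in E$ and $(Y,\dist/s_n,y_n)\to Y'$, and that some measures concentrated on $E$ converge to a nonzero $(N-1)$-Frostman measure on $Y'$. Then $Y'$ splits $\R^{j+1}$.
\end{lemma}
\begin{proof}
Suppose first that $\mu\{\vartheta_N<\infty\}>0$. Choose $E$ such that $W(y;0^+,t)\to0$ uniformly on $E$ as $t\to0$. All limits of points of $E$ are then vertices, and Lemma \ref{cone}(ii) shows that $Y'$ splits $\R^{N-1}$.

Suppose now that $\vartheta_N=\infty$ holds $\mu$-almost everywhere, and write $Y=\R^j\times Z$. The space $Z$ is not a point, because $j<N-1$. We can therefore choose $q\in Z$ such that $\mu$ is not concentrated on $\R^j\times\{q\}$. The function
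\[
\psi(a,z)=\tfrac12\dist_Z(q,z)^2=\psi_{(0,q)}(a,z)-\tfrac12|a|^2
\]
has a Radon measure as its Laplacian, by (P2). By Vitali's lemma, $\limsup_{s\to0}s^{1-N}|\Delta\psi|(B_s(y))$ is finite for $\cH^{N-1}$-almost every $y$, and hence for $\mu$-almost every $y$. Since $\meas(B_s(y))/s^N\to\infty$, we get
\[
s\,|\Delta\psi|(B_s(y))/\meas(B_s(y))\to0\qquad\text{for $\mu$-almost every }y.
\]
Choose $E$ disjoint from $\R^j\times\{q\}$ and such that this convergence is uniform on $E$. By (P5), the functions $(\psi-\psi(y_n))/s_n$ subconverge strongly to a harmonic function on $Y'$. Its gradient has constant nonzero length and is orthogonal to the gradients of the $j$ Euclidean coordinates. We conclude by (P6).
\end{proof}

\begin{proof}[Proof of Proposition \ref{dense}]
Let $0\le j<N-1$, and assume that the proposition holds whenever the limit splits $\R^{j+1}$. Consider an admissible sequence whose limit $Y$ splits $\R^j$, and take $E$ from Lemma \ref{gain}.

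Apply Lemma \ref{loc} to $\mu|_E$ with $\eps=1/i$, $i\to\infty$, then rescale and normalize. A subsequence of the resulting rescalings of $Y$ is admissible, with $r_i=0$. By Lemma \ref{gain} its limit splits $\R^{j+1}$. The inductive assumption then provides a point $y\in E$ with
\[
\liminf_{s\to0}s^{1-N}\mu(E\cap B_s(y))>0.
\]

Take a tangent space $Y'$ of $Y$ at $y$, along radii $s_i\to0$. The measures $s_i^{1-N}\mu|_{E\cap\bar B_{s_i}(y)}$ subconverge to a nonzero $(N-1)$-Frostman measure. By Lemma \ref{gain} again, $Y'$ splits $\R^{j+1}$. By a diagonal argument, there are indices $n_i\to\infty$ and points $y_i\in X_{n_i}$ such that
\[
(X_{n_i},\dist/s_i,y_i)\to Y',\qquad r_{n_i}/s_i\to0,\qquad\liminf_is_i^{1-N}\mu_{n_i}(B_{s_i}(y_i))>0.
\]
Endow these spaces with the measures $s_i^{1-N}\mu_{n_i}|_{B_{s_i}(y_i)}$. A subsequence is admissible, and the inductive assumption applies to it. Scaling back gives the conclusion for the original sequence.
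\end{proof}

\subsection{Proof of Proposition \ref{example}}

For small $\eps>0$, let $H(\rho)=1-\eps\log(1+\rho^2)$, and let $\rho_*$ be its positive zero. Consider
\[
g=H^{-1}\di\rho^2+\rho^2\di\varphi^2+H\di\zeta^2,\qquad0\le\rho\le\rho_*,
\]
where $\varphi$ has period $2\pi$ and $\zeta$ has period $4\pi/|H'(\rho_*)|\ge2\pi\rho_*/\eps$. With these periods $g$ closes up smoothly at both ends and defines a metric on $M=S^3$.

Let $t$ be the distance from the \emph{axis} $\{\rho=0\}$. Then $g=\di t^2+f^2\di\varphi^2+h^2\di\zeta^2$, where $f=\rho$, $h=\sqrt H$, $\dot f=h$ and $\dot h=H'/2$. The usual formulas for doubly warped products give the Ricci eigenvalues
\[
-\frac12\Big(H''+\frac{H'}\rho\Big)=\frac{2\eps}{(1+\rho^2)^2}\quad\text{(twice)},\qquad-\frac{H'}\rho=\frac{2\eps}{1+\rho^2}.
\]
So $M$ has positive Ricci curvature. Since $h$ decreases, $f\ge th$. Together with $|\dot h|\le\eps/f$, this gives
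\begin{equation}\label{slow}
|h(t)^2-h(s)^2|\le2\eps\,|\log(t/s)|.
\end{equation}

Fix $0<\tau<1/4$, and define $t_0<t_1$ by $h(t_0)=1/2$ and $h(t_1)=\tau$. By \eqref{slow}, $r:=t_0/t_1\to0$ as $\eps\to0$. Let $s=s_\eps\in[t_0,t_1]$ satisfy $h(s)\to b\in[\tau,1/2]$. Then $h(st)/h(s)\to1$ and $f(st)/s\to bt$, locally uniformly for $t>0$, and $1\le h(st)/h(s)\le1/\tau$ for $t\le1$. The period of $h(s)\zeta/s$ tends to infinity, because $s\le\rho_*/\tau$. Hence $(M,g/s^2)$, based at a point of the axis, converges to $\R\times C_b$, where $C_b$ is the two-dimensional cone of angle $2\pi b$.

Now let
\[
X=(M,g/t_1^2)\times\R^{k-1}\times[0,\infty)^{N-k-2},\qquad\Gamma=\{\rho=0\}\times\R^{k-1}\times\{0\},
\]
and let $p$ be the point of $\Gamma$ at which $\zeta$ and the Euclidean coordinates vanish. The space $X$ is $\ncRCD(0,N)$, and it is smooth if $k=N-2$. As $\eps\to0$, its rescalings around points of $\Gamma$ at scales in $[r,1]$ subconverge to spaces of the compact family
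\[
\R^k\times C_b\times[0,\infty)^{N-k-2},\qquad0\le b\le1/2,
\]
where $C_0$ is a half-line.

In these spaces, every geodesic having the tip as an interior point lies in $\R^k$. So the closed unit ball around the tip contains no isometric copy of $\{\pm e_1,\dots,\pm e_{k+1}\}\subset\R^{k+1}$. The closed unit ball of any cone splitting $\R^{k+1}$ does contain one. By compactness there is $\eta=\eta(N)\in(0,1/10)$ such that $\Gamma\subset\cS^k_{2\eta,r}$ for $\eps$ small. The triangle inequality then gives $T_{\eta r}(\Gamma)\subset\cS^k_{\eta,r}$.

The volume form of $M$ is $\rho\di\rho\di\varphi\di\zeta$, and $f(t)\ge t/2$ for $t\le t_0$. Therefore the set
\[
\{t<\eta t_0/2,\ |\zeta|\le t_1/(8\tau)\}\subset M
\]
has volume at least $c(N)r^2/\tau$ for the metric $g/t_1^2$. For $\eps$ small it lies within distance $1/4$ of the base point, since distances along the axis are asymptotic to $\tau|\zeta|/t_1$. Multiply it by the ball of radius $1/8$ in $\R^{k-1}$ and by the ball of radius $\eta r/2$ in $[0,\infty)^{N-k-2}$. We obtain
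\[
\cH^N\big(\cS^k_{\eta,r}\cap B_{1/2}(p)\big)\ge c(N)\,\tau^{-1}r^{N-k}.
\]
On the other hand, $\cH^N(B_1(p))\to2^{k+2-N}\tau\omega_N$ as $\eps\to0$, where $\omega_N$ is the volume of the Euclidean unit ball. The choice $\tau=2^Nv/\omega_N$ completes the proof.\qed

\end{document}
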